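\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\G{\Gamma}
\def\W{\mathcal W}
\def\T{\mathcal T}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\e{\varepsilon}
\def\ssm{\smallsetminus}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Residually finite Noetherian groups and their automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E26, 20F06, 20F28, 20F67}
\keywords{Residual finiteness, maximum condition, Rips construction, outer automorphisms}

\begin{abstract}
We construct non-cyclic, torsion-free, residually finite groups $N$ in which every subgroup is cyclic or has finite index. These groups satisfy the maximum condition but are not virtually polycyclic, which answers a question of Kargapolov. Any countable group can be prescribed as $\Out(N)$, which solves a problem of Bumagin and Wise. The main tool is a version of the Rips--Wise construction in which the generators of the kernel are specified in advance, and which can be iterated without losing residual finiteness.
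\end{abstract}

\maketitle

A group is \emph{Noetherian} if all of its subgroups are finitely generated. Virtually polycyclic groups are Noetherian and residually finite, and in 1965 Kargapolov asked whether they are the only groups with both properties \cite[Problem 1.31]{Kou}. Ol'shanskii \cite{Ol1} constructed Noetherian groups that are not virtually polycyclic, but his examples are simple. The closest residually finite examples are those of Ershov and Jaikin-Zapirain \cite{EJ}: infinite, finitely generated $p$-groups in which every \emph{finitely generated} subgroup is finite or has finite index. Their theorem does not exclude infinite locally finite subgroups, so it does not settle the question. Our first aim is to answer it in the negative.

\begin{theorem}\label{t:noeth}
There is a $2$-generator, torsion-free, residually finite group $N$, not cyclic, in which every subgroup is cyclic or has finite index. In particular $N$ is Noetherian and is not virtually polycyclic.
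\end{theorem}

Our second aim concerns automorphisms. Bumagin and Wise \cite{BW} proved that every countable group is the outer automorphism group of a finitely generated group, and that the latter can be taken residually finite if the former is finitely presented. They asked whether it can always be taken residually finite. Logan \cite{Lo1,Lo2} obtained partial results for further classes of groups; we know of no earlier complete solution.

\begin{theorem}\label{t:out}
For every countable group $Q$, the group $N$ in Theorem \ref{t:noeth} can be chosen so that $\Out(N)\cong Q$.
\end{theorem}

Both statements are contained in Theorem \ref{t:precise}, at the end of the paper.

The starting point is an idea of Bridson \cite{Br}. The construction of Rips \cite{Ri}, in Wise's residually finite form \cite{W1}, produces an extension $1\to N\to\G\to Q\to1$ by setting chosen elements equal to long words in the generators of $N$. Bridson observed that if $Q$ is invisible to finite groups then $N$ maps onto every finite quotient of $\G$, so that $Q$ acts on $N$ by automorphisms that look inner, as in the example of Nikolov and Segal \cite{NS}. We use this idea infinitely often. Relations of Rips type, imposed inside the kernel of a finite quotient, force a chosen pair of elements to generate a subgroup of finite index in $N$. A second, temporary, set of such relations makes $Q$ invisible and supplies the next finite quotient. Taking limits of small cancellation quotients is Ol'shanskii's method \cite{Ol2}, and Osajda \cite{Os} carried finite quotients through such a limit.

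The difficulty is to keep every stage residually finite, since hyperbolicity alone does not ensure this \cite{OA}. Cubical small cancellation \cite{W3,FW,Ar} applies when the relators have short overlaps with hyperplanes. Our relators must lie almost entirely in an arbitrary $2$-generator subgroup, which may stabilise a hyperplane, so no single cubulation will serve. We therefore carry along a whole family of wall systems with uniform geometry.

\section{Building Quotients}

Each hyperbolic group $G$ comes with a finite generating set, and $X$ denotes its Cayley graph. We use the standard geometry of quasigeodesics \cite{BH}, and the following facts about an element $x\ne1$ of a torsion-free hyperbolic group. There is $\tau(x)>0$ such that $|x^k|-k\tau(x)$ is non-negative and bounded for $k\geq0$. The centraliser $C_G(x)$ is cyclic, quasiconvex and malnormal. For each $\rho$, the $\rho$-neighbourhoods of two distinct left cosets of $C_G(x)$ intersect in a set of uniformly bounded diameter. The same holds for a coset of $C_G(x)$ and a coset of $C_G(x')$, unless $x$ and $x'$ are \emph{commensurable}, that is, have conjugate non-zero powers.

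\subsection{The Basic Construction}

A \em{wall}\rm{} $W$ is a partition of $G$ into two parts, together with a non-empty set $|W|\subset G$, its \emph{carrier}, that contains both ends of every edge of $X$ cut by the partition. A \emph{wall system of weight $\nu\ge1$} is a $G$-equivariant family $\W$ of walls, repetitions allowed, such that each vertex lies in at most $\nu$ carriers. Let $d_\W(u,v)$ be the number of walls separating $u$ from $v$, and put $\|g\|_\W=\lim_k d_\W(1,g^k)/k$.

We call $G$ \emph{supple} if it is torsion-free and hyperbolic and there are a number $\kappa$ and positive functions $\e,M$ on $G\ssm\{1\}$ with the following property. For every finite $E\subset G\ssm\{1\}$ there is a wall system $\W$, of some weight $\nu$, such that
\begin{enumerate}
\item[(a)] every carrier is $\kappa$-quasiconvex;
\item[(b)] $\|g\|_\W\ge\e(g)\nu$ for all $g\ne1$;
\item[(c)] no carrier contains both $v$ and $vg^k$ with $g\in E$ and $k\ge M(g)$.
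\end{enumerate}
It is essential that $\kappa$, $\e$ and $M$ do not depend on $E$.

\begin{theorem}\label{main}
Let $G$ be supple, let $x,y\in G$ be elements that do not commute, let $k_1,\dots,k_s\in G$, and let $P\subset G\ssm\{1\}$ be finite. There are words $w_1,\dots,w_s$ in two letters such that the quotient $\bar G$ of $G$ by the relations $k_j=w_j(x,y)$ has the following properties.
\begin{enumerate}
\item $\bar G$ is supple.
\item Each $g\in P$ has non-trivial image, and $C_G(g)$ maps onto the centraliser of this image.
\end{enumerate}
Given also non-commuting $x',y'\in G$ with $x'$ not commensurable with $x$, one can arrange that
\begin{enumerate}
\item[(3)] $w_1(x',y')$ has non-trivial image in $\bar G$.
\end{enumerate}
\end{theorem}

The next two lemmas show that supple groups exist and have plenty of finite quotients.

\begin{lemma}\label{l:free}
If $G$ is supple then so is $G*\Z$. In particular, finitely generated free groups are supple.
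\end{lemma}

\begin{proof}
The Cayley graph of $G*\langle t\rangle$ is a tree of copies of $X$ joined by $t$-edges. Put a system of weight $\nu$ in each copy, keeping the carriers and extending the partitions so that no further edges are cut. For each $t$-edge add $\nu$ walls that cut only that edge and are carried by its ends. The result has weight $3\nu$ and satisfies (a). Elements conjugate into $G$ keep their value of $\|g\|$, and the others have $\|g\|\geq\nu$. If $v$ and $vg^k$ lie in one carrier with $k\ge2$, then $g\in G$, so (c) is inherited. Finally, the trivial group is supple.
\end{proof}

\begin{lemma}\label{l:rf}
A torsion-free hyperbolic group with a wall system satisfying {\rm(a)} and {\rm(b)} is residually finite.
\end{lemma}

\begin{proof}
Consider Sageev's CAT(0) cube complex dual to the distinct non-trivial partitions in the system. Each partition occurs at most $\nu$ times, so by (b) every non-trivial element has unbounded orbits, and the action is free. It is cocompact by the usual argument \cite{Sa,HrW}: if two partitions cross then their carriers are a bounded distance apart; finitely many pairwise close $\kappa$-quasiconvex sets all meet one ball of bounded radius; and boundedly many carriers meet such a ball. A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special \cite{Ag}, hence residually finite \cite{HW}.
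\end{proof}

We shall use (c) in the following form.

\begin{lemma}\label{l:avoid}
Let $G$ be supple, $g\ne1$ and $\rho\ge0$. There are a finite set $E(g,\rho)$ and an integer $M(g,\rho)$ such that, in any system satisfying {\rm(c)} for $E(g,\rho)$, no carrier passes within $\rho$ of all of $v,vg,\dots,vg^{M(g,\rho)}$.
\end{lemma}

\begin{proof}
Take $E(g,\rho)=\{b^{-1}gb: |b|\le\rho\}$. If a carrier contains $vg^ib_i$, with $|b_i|\le\rho$, for sufficiently many $i$, then some $b$ occurs at two indices differing by $k\ge M(b^{-1}gb)$. The two vertices differ by $(b^{-1}gb)^k$, contrary to (c).
\end{proof}

The rest of this section is devoted to the proof of Theorem \ref{main}.

\subsection{The Relators}

Let $C=C_G(x)$ and choose $e_j\in\{0,1\}$ with $k_j^{-1}y^{e_j}\notin C$. For integers $n\geq3$ and $p\geq1$ put $m=snp$ and $m_{ji}=m+((j-1)n+i)p$, where $1\le j\le s$ and $1\le i\le n$. These exponents lie in $[m,2m]$ and differ pairwise by at least $p$. Define
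$$w_j(x,y)=y^{e_j}x^{m_{j1}}\,y\,x^{m_{j2}}\cdots y\,x^{m_{jn}},\qquad r_j=k_j^{-1}w_j(x,y).$$
Let $R$ be the normal closure of the $r_j$, so that $\bar G=G/R$ has Cayley graph $\bar X=R\backslash X$.

Spell $r_j$ by concatenating geodesic words for $k_j^{-1}y^{e_j}$, for the letters $y$, and for the powers of $x$. The last of these are called \emph{blocks}. Let $Y_j$ be the bi-infinite path through $1$ that reads this word periodically. An \emph{axis} is a translate $Y=gY_j$, indexed by $j$ and the coset $g\langle r_j\rangle$ and parametrised by arc length. The element $r_Y=gr_jg^{-1}$ translates $Y$ along itself through the length $L_Y$ of the word.

A \emph{constant} will mean a number independent of $n$, of $p$ and of the choice of wall system. We first take $n$ large in terms of the constants, and then $p$ large in terms of $n$. Put
$$\theta=1000\,m\,|x|.$$
Then $\theta$ exceeds any given constant, and $L_Y/\theta\ge n\tau(x)/(1000|x|)$ is as large as we wish. We write $O(\theta)$ for a quantity bounded by an absolute multiple of $\theta$, and $\alpha\approx\beta$ if $\alpha-\beta=O(\theta)$.

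Consecutive blocks run along distinct cosets of $C$, so the Gromov products at their junctions are bounded by a constant. Hence the axes are quasigeodesics with constant parameters, and two points of $Y$ whose parameters differ by $\ell$ are at distance at least $\min\{\ell,L_Y\}-\theta$.

For each vertex $v$ choose, equivariantly, a nearest vertex of $Y$, and let $t_Y(v)$ be its parameter. For vertices or sets of vertices $A,A'$ put $d_Y(A,A')=\diam(t_Y(A)\cup t_Y(A'))$. This satisfies the triangle inequality. We need two standard properties of projections. Let $\sigma$ be a geodesic from $u$ to $v$, and let $J$ be the interval with ends $t_Y(u)$ and $t_Y(v)$.
\begin{enumerate}
\item[(H1)] The values of $t_Y$ on $\sigma$ lie within $\theta$ of $J$. A vertex of $\sigma$ whose value is more than $\theta$ from both ends of $J$ lies within $\theta$ of $Y$.
\item[(H2)] If $d_Y(u,v)\ge\theta/2$, then $\sigma$ passes within a constant distance of each point of $Y$ with parameter in $J$, and
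$$d(u,v)\ge d(u,Y)+\min\{d_Y(u,v),L_Y\}+d(Y,v)-2\theta.$$
\end{enumerate}

\begin{lemma}\label{l:pieces}
If $Y\ne Z$ are axes, then $\diam t_Y(Z)\le\theta/2$, and for every vertex $v$
\begin{equation}\label{e:B}
\min\{d_Y(v,Z),\,d_Z(v,Y)\}\le\theta .
\end{equation}
\end{lemma}

\begin{proof}
If $\diam t_Y(Z)>\theta/2$, then $Z$ stays within a constant distance of at least $100$ consecutive blocks of $Y$. A block in the middle of this stretch has a long overlap with some block of $Z$, so the two run along the same coset of $C$. Neither has a long overlap with a neighbour of the other, so their ends agree up to a constant. Since $p$ is large, their exponents are equal. Apply this to two consecutive blocks. The exponents determine $j$, $i$ and the direction of travel, so some $g\in G$ carries $Y$ to $Z$ and carries both blocks to their counterparts. Then $g$ preserves two distinct cosets of $C$. By malnormality $g=1$, a contradiction.

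If $d_Y(v,Z)>\theta$, then a shortest path from $v$ to $Z$ passes within a constant distance of $Y$. So $t_Z(v)$ is within a constant of $t_Z(Y)$, which gives \eqref{e:B}.
\end{proof}

\subsection{Small Cancellation}

The results of this subsection are of a familiar kind \cite{Ol2,De}. We include proofs because we need their precise form. The first is a version of Greendlinger's lemma, proved by a variant of the windmill argument of \cite{DGO,CMM}.

\begin{lemma}\label{l:green}
For every $z\in R\ssm\{1\}$ and every vertex $o$ there is an axis $Y$ with $d_Y(o,zo)\ge L_Y-8\theta$.
\end{lemma}

\begin{proof}
We build sets of axes $\emptyset=\A_0\subset\A_1\subset\cdots$ such that $\A_k$ is invariant under $R_k=\langle r_Y:Y\in\A_k\rangle$ and the orbit $O_k=R_ko$ satisfies
\begin{equation}\label{e:ind}
\diam t_Y(O_k)\le6\theta\quad\text{for all }Y\notin\A_k .
\end{equation}
Call $Y\notin\A_k$ \emph{hidden} if some other axis $Z\notin\A_k$ has $d_Z(v,Y)>\theta$ for all $v\in O_k$. In that case $\diam t_Y(O_k)\le2\theta$, by \eqref{e:B}. Let $\B$ be the set of axes outside $\A_k$ that are not hidden, let $H=\langle r_Y:Y\in\B\rangle$, and put $\A_{k+1}=H(\A_k\cup\B)$. As $R_k$ preserves $\B$, we have $R_{k+1}=HR_k$, and this group preserves $\A_{k+1}$.

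Let $h=h_1\cdots h_l$, where $l\geq 1$, $h_i\in\langle r_{Y^i}\rangle\ssm\{1\}$, and the $Y^i\in\B$ satisfy $Y^i\ne Y^{i+1}$. We claim that for $v'\in O_k$:
\begin{enumerate}
\item[(i)] $d_{Y^1}(v,hv')\ge L_{Y^1}-8\theta$ for all $v\in O_k$;
\item[(ii)] for each $Y\in\B\ssm\{Y^1\}$, some $v\in O_k$ has $d_Y(v,hv')\le2\theta$.
\end{enumerate}
By induction on $l$ and \eqref{e:ind}, we have $d_{Y^1}(v,h_2\cdots h_lv')\le8\theta$ for all $v\in O_k$. Since $h_1$ shifts $t_{Y^1}$ by at least $L_{Y^1}$, (i) follows. As $Y$ is not hidden, (i) gives $d_{Y^1}(Y,hv')>\theta$, and so $d_Y(Y^1,hv')\le\theta$. As $Y^1$ is not hidden, (ii) follows.

To verify \eqref{e:ind} for $k+1$ it is enough to bound $d_Y(v,hv')$ for $Y\notin\A_{k+1}$. Every $H$-translate of $Y$ is hidden, so each set $h_1\cdots h_iO_k$ has $t_Y$-diameter at most $2\theta$. Put $Z^i=h_1\cdots h_{i-1}Y^i$. Since no $Y^i$ is hidden, consecutive terms of $v,Z^1,\dots,Z^l,hv'$ have $d_Y\le4\theta$. Applying (ii) to $(h_1\cdots h_{i-1})^{-1}$ and (i) to $h_i\cdots h_l$ gives $d_{Z^i}(v,hv')>2\theta$. By \eqref{e:B}, each $Z^i$ therefore has $d_Y\le\theta$ with $v$ or with $hv'$. Hence $d_Y(v,hv')\le6\theta$.

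Every axis lies in some $\A_k$. If not, take an exception $Y$ nearest to $o$. Any axis hiding $Y$ is strictly nearer to $o$, and for large $k$ the finitely many such axes all lie in $\A_k$. Then $Y\in\A_{k+1}$, a contradiction. Thus $z\in R_{k+1}\ssm R_k$ for some $k$. Write $z=hz'$ with $z'\in R_k$, and apply (i).
\end{proof}

\begin{lemma}\label{l:lift}
Let $u$ and $v$ be vertices of $X$.
\begin{enumerate}
\item If $v$ is a nearest point of $Rv$ to $u$, then $d_Y(u,v)\le L_Y/2+O(\theta)$ for all $Y$.
\item If $d_Y(u,v)\le L_Y/3$ for all $Y$, then $v$ is the unique nearest point of $Rv$ to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some power of $r_Y$ moves $v$ to within $d(u,Y)+L_Y/2+d(Y,v)$ of $u$, so (1) follows from (H2). If $zv$ is a nearest point and $z\neq1$, choose $Y$ with $d_Y(v,zv)\ge L_Y-8\theta$. Then (1) gives $d_Y(u,v)\ge L_Y/2-O(\theta)$, which proves (2).
\end{proof}

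\begin{prop}\label{p:sc}
$\bar G$ is torsion-free and hyperbolic, and satisfies {\rm(2)} and {\rm(3)} of Theorem \ref{main}.
\end{prop}

\begin{proof}
Take $K$ much larger than every $L_Y$. Suppose that a non-empty word is trivial in $\bar G$ and that its subwords of length at most $K$ are geodesic in $\bar G$. It labels a local geodesic in $X$ from $1$ to some $z\in R\ssm\{1\}$. By Lemma \ref{l:green} this path runs along an axis $Y$ for a length $L_Y-O(\theta)$. The ends of that subpath are only $O(\theta)$ apart in $\bar X$, a contradiction. So $\bar G$ has a Dehn presentation and is hyperbolic.

Suppose that $h\in G$ is a shortest element whose image is non-trivial and has finite order $k$. The periodic path reading a geodesic word for $h$ has all of its subpaths of length at most $|h|$ geodesic in $\bar X$. In $X$ it is a quasigeodesic with parameters depending only on $G$. Since $h^k\in R\ssm\{1\}$, it runs along an axis $Y$ for a length $L_Y-O(\theta)$. If $|h|\geq0.6L_Y$, this contradicts Lemma \ref{l:lift}(1). Otherwise $Y$ and $hY$ overlap for a length $0.4L_Y-O(\theta)$, so $hY=Y$ and $h\in R$, again a contradiction.

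Let $g\in P$. As $|g|\le\theta$, Lemma \ref{l:green} shows that $g\notin R$. Let $h$ be a shortest lift of an element commuting with the image of $g$. If $hg\ne gh$, some axis has $d_Y(gh,hg)\ge L_Y-8\theta$. Now $d_Y(1,g)$ and $d_Y(h,hg)$ are $O(\theta)$, while $d_Y(1,h)$ and $d_Y(g,gh)$ are at most $L_Y/2+O(\theta)$. So the last two are both $\approx L_Y/2$. Thus $[1,h]$ runs for this length along both $Y$ and $g^{-1}Y$, starting at distances $\approx d(1,Y)$ and $\approx d(g,Y)$ from $1$. These distances agree up to $O(\theta)$, so $g^{-1}Y=Y$ by Lemma \ref{l:pieces}. This gives $g\in R$, which is false. Hence $hg=gh$, and (2) holds.

The path reading $w_1(x',y')$ is a quasigeodesic with constant parameters, made of $n$ long pieces that run along cosets of $C_G(x')$. If its endpoint lay in $R$, it would run along a whole block of some axis. A coset of $C$ and a coset of $C_G(x')$ would then overlap for a length that tends to infinity with $p$. This is impossible, so (3) holds.
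\end{proof}

\subsection{Walls in the Quotient}

A wall \emph{crosses} an axis $Y$ if it cuts a finite, odd number of edges of $Y$. Its \emph{position} on $Y$ is then the least parameter of a vertex of $Y$ in its carrier.

\begin{lemma}\label{l:dense}
There are a finite set $E_0$ and an integer constant $\mu$ with the following property. Let $\W$ have weight $\nu$ and satisfy {\rm(a)}, {\rm(b)}, and {\rm(c)} for $E_0$. Then $\diam t_Y(|W|)$ is bounded by a constant, for all $W$ and $Y$. An interval of length $\ell$ contains the positions of at most $\nu(\ell+1)$ walls crossing $Y$, and of at least $\nu\ell/\mu$ if $\ell\ge\theta$.
\end{lemma}

\begin{proof}
If $t_Y(|W|)$ is large then a long subpath of some block lies within a constant distance of $|W|$. Lemma \ref{l:avoid}, applied to $x$, provides $E_0$ and a constant bound $D$ on this diameter. The upper estimate is clear. By (b) and subadditivity, at least $m\e(x)\nu$ walls separate the ends of a block. All but at most $2(D+1)\nu$ of these have carriers that meet $Y$ only inside the block, and so cross $Y$. An interval of length $\ell\ge\theta$ contains at least $\ell/(6m|x|)$ whole blocks, so we may take $\mu=\lceil12|x|/\e(x)\rceil$.
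\end{proof}

Put $q=100\mu$ and $\lambda=\min_Y L_Y/(2q\mu)$. We take $n$ so large that $\lambda$ is much greater than each of the quantities $O(\theta)$ below.

Let $\W$ be as in Lemma \ref{l:dense}. Repeating each wall $2q$ times, and multiplying $\nu$ by $2q$, we may assume that the number of $\langle r_Y\rangle$-orbits of walls crossing $Y$ is $2qB$ for an integer $B=B_Y$. Then $\nu\lambda\le B\le\nu L_Y/(2q)$. Number the walls crossing each axis by the integers, in order of position, in such a way that $G$ carries these numberings to one another up to shifts by multiples of $2qB$.

Fix a function $\chi:\bar G\to\{3,5\}$ that factors through a finite quotient; for the moment it may be constant. Give the axis $gY_j$ the \emph{colour} $\chi(\bar g)$, where $\bar g$ is the image of $g$. On an axis $Y$ of colour $e$, declare the walls numbered $i$ and $i+eB$ to be \emph{partners} whenever $\lfloor i/B\rfloor$ is even. Each wall crossing $Y$ has exactly one partner on $Y$, and the pairings are $R$-invariant. By Lemma \ref{l:dense},
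\begin{equation}\label{e:chord}
\text{the positions of partners differ by between $3\lambda-1$ and $L_Y/10$.}
\end{equation}

Partnership generates an equivalence relation on $\W$. Two members of a class are joined by a \emph{chain} $W_0,Y^1,W_1,\dots,Y^l,W_l$, in which $W_{i-1}$ and $W_i$ are partners on $Y^i$, and $Y^i\ne Y^{i+1}$.

\begin{lemma}\label{l:chain}
Given such a chain, let $u\in|W_0|$ and $v\in|W_l|$.
\begin{enumerate}
\item $t_{Y^i}(u)$ and $t_{Y^i}(v)$ are, up to $O(\theta)$, the positions of $W_{i-1}$ and $W_i$ on $Y^i$.
\item If $Y$ is not in the chain, then $d_Y(u,v)=O(\theta)$.
\item A geodesic $[u,v]$ is covered by the segments between consecutive terms of a sequence of its vertices $u,u_1,v_1,\dots,u_l,v_l,v$, where $d_{Y^i}(u_i,v_i)>\lambda$ and $d(u_i,v_i)\le L_{Y^i}$. Each of the remaining segments lies within $\rho_1=\kappa+O(\theta)$ of a single carrier $|W_i|$.
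\end{enumerate}
\end{lemma}

\begin{proof}
Both $Y^i$ and $Y^{i+1}$ meet $|W_i|$. Hence the projection of each to the other lies within $2\theta$ of the position of $W_i$. If $t_{Y^i}(u)$ is within $3\theta$ of the position of $W_{i-1}$, then $d_{Y^i}(u,Y^{i+1})>\theta$ by \eqref{e:chord}. So $d_{Y^{i+1}}(u,Y^i)\le\theta$, and $t_{Y^{i+1}}(u)$ is within $3\theta$ of the position of $W_i$. Induction and symmetry give (1).

For (2), consecutive terms of $u,Y^1,\dots,Y^l,v$ meet a common carrier, so have $d_Y=O(\theta)$. By (1) and \eqref{e:B}, each $Y^i$ has $d_Y\le\theta$ with $u$ or with $v$. This proves (2).

For (3), use (1) and (H2) to choose $u_i,v_i\in[u,v]$ within $O(\theta)$ of the points of $Y^i$ at the positions of $W_{i-1}$ and $W_i$. Then apply \eqref{e:chord} and (a).
\end{proof}

Let $\T$ be a class, and let $|\T|$ be the union of the carriers of its members. The edges cut by an odd number of members of $\T$ meet every loop in $X$ an even number of times, so they define a partition of $G$. In this way $\T$ is a wall with carrier $|\T|$. By Lemma \ref{l:chain} and \eqref{e:chord}, we have $d_Y(u,v)\le L_Y/3$ for all $u,v\in|\T|$ and all $Y$. Lemma \ref{l:lift}(2) now gives the following.
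\begin{enumerate}
\item[($*$)] $|\T|$ injects into $\bar X$. A geodesic of $\bar X$ joining two points of its image lifts to a geodesic joining the corresponding points of $|\T|$.
\end{enumerate}

Only finitely many members of $\T$ cross a given axis, and they come in pairs. So every class cuts every axis an even number of times. Consider the image in $\bar X$ of the set of edges cut by $\T$. A loop labelled $r_j$ lifts to one period of an axis $Y$. The number of its edges in this image is the sum, over the cosets $\langle r_Y\rangle z$ in $R$, of the number of edges of $Y$ cut by $z\T$, and so it is even. The same is true for the image of a loop in $X$. These two kinds of loop normally generate $\pi_1\bar X$. Hence $\T$ descends to a wall $\bar\T$ in $\bar X$, carried by the image of $|\T|$.

Let $\bar\W$ be the family of these walls, one for each $R$-orbit of classes and each of the finitely many left translates of $\chi$. If there are $c$ translates, then $\bar\W$ is a wall system for $\bar G$ of weight $c\nu$. By ($*$) and Lemma \ref{l:chain}(3), it satisfies (a) with $\bar\kappa=\rho_1+\max L_Y$. This number does not depend on $\W$ or on $\chi$.

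\subsection{Periodic Geodesics}

It remains to obtain (b) and (c) for $\bar G$. Let $g\in\bar G\ssm\{1\}$. The shortlex geodesic words for the elements of the quasiconvex subgroup $\langle g\rangle$ form a regular language \cite{GS}, which has boundedly many words of each length. Such a language is a finite union of sets $\{U_0U^jU_1:j\ge0\}$ \cite{PS}. We call the non-empty words $U$ that occur here the \emph{periods} of $g$. There is at least one. Each represents a conjugate of a non-zero power of $g$, and all of its powers are geodesic in $\bar G$.

Given a period $U$, let $h\in G$ be the element it represents, and let $\gamma$ be the $h$-invariant geodesic line in $X$ through $1$ that reads $U$ periodically. Call $U$ \emph{shallow} if $\diam t_Y(\gamma)\le\lambda$ for every axis $Y$, and \emph{deep} otherwise.

If $U$ is deep, fix $Y$ with $\diam t_Y(\gamma)>\lambda$. By Lemma \ref{l:lift}(1), $t_Y$ has a least value $\alpha$ and a greatest value $\beta$ on $\gamma$. Fix a segment $\sigma\subset\gamma$ on which both are attained and whose ends are more than $2\theta$ from $Y$. It follows from (H1) that
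\begin{equation}\label{e:ends}
\text{any geodesic containing $\sigma$ has ends with $t_Y\approx\alpha$ and $t_Y\approx\beta$.}
\end{equation}
None of these choices involves $\W$ or $\chi$.

\begin{prop}\label{p:b}
$\bar\W$ satisfies {\rm(b)}, with a function $\bar\e$ that does not depend on $\W$ or on $\chi$.
\end{prop}

\begin{proof}
It suffices to bound $\|\bar h\|_{\bar\W}/c\nu$ from below, for a period $U$ as above. By ($*$), at most one class in each $R$-orbit has a carrier meeting $\gamma$. So we may work in $X$, with each translate of $\chi$ in turn, and count the classes that separate $1$ from $h^k$.

Suppose that $U$ is shallow. By Lemma \ref{l:chain}(1) and \eqref{e:chord}, at most one member of each class has a carrier meeting $\gamma$. The count is therefore $d_\W(1,h^k)\ge k\e(h)\nu$.

Suppose that $U$ is deep. The walls crossing $Y$ with positions in $[\alpha+\lambda/4,\beta-\lambda/4]$ are numbered by an interval $I=[i_0,i_1]$ of at least $\nu$ integers. Fewer than $B$ positions lie in $[\alpha-\lambda/10,\alpha+\lambda/4]$, and likewise at the other end. Let $i\in I$. If $\lfloor i/B\rfloor$ is odd and $i\le i_0+2B$, the partner has number at most $i_0-B$. If $\lfloor i/B\rfloor$ is even and $i\ge i_1-2B$, the partner has number at least $i_1+B$. At least $\min\{|I|,B\}\geq\nu$ elements of $I$ are of one of these two kinds. We have thus found $\nu$ walls $W$, numbered in $I$, whose partners $W'$ have positions outside $[\alpha-\lambda/10,\beta+\lambda/10]$.

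We claim that $W$ is the only member of its class whose carrier meets $\gamma$. If the chain from $W$ to another member $W''$ begins with $Y$, then $t_Y(|W''|)$ lies within $O(\theta)$ of the position of $W'$, so $|W''|$ misses $\gamma$. Otherwise, prefixing $W',Y$ to the chain shows that $t_Y(|W''|)$ lies within $O(\theta)$ of the position of $W$. By (H1), a vertex of $|W''|\cap\gamma$ would then be within $O(\theta)$ of $|W|$. But Lemma \ref{l:chain}(1) and (H2), applied to the first axis of the chain, show that $|W''|$ is more than $\lambda$ from $|W|$. This proves the claim.

By \eqref{e:ends}, $|W|$ meets $\gamma$ only in $\sigma$. Join the ends of $\sigma$ by a path that goes directly to $Y$, runs along $Y$, and returns directly. Only its middle part meets $|W|$, and this part contains all of $|W|\cap Y$. Since $W$ crosses $Y$, it separates the ends of $\sigma$.

Choose $k_0$ so that the segments $h^{ik_0}\sigma$, $i\in\Z$, are disjoint. The argument applies to each of them, whatever the colour of $h^{ik_0}Y$, and yields distinct classes. Hence $\|\bar h\|_{\bar\W}\ge c\nu/k_0$.
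\end{proof}

Taking $\chi$ constant, we deduce from Lemma \ref{l:rf} that $\bar G$ is residually finite. This allows us to choose better colourings. Our use of the Lov\'asz Local Lemma follows that in \cite{ABT}.

\begin{lemma}\label{l:colour}
There is a function $\ell:\bar G\ssm\{1\}\to\mathbb N$ with the following property. For each finite $E\subset\bar G\ssm\{1\}$ there is a map $\chi:\bar G\to\{3,5\}$ that factors through a finite quotient and is non-constant on $\{v,vg,\dots,vg^{\ell(g)}\}$ for all $v\in\bar G$ and $g\in E$.
\end{lemma}

\begin{proof}
List the non-trivial elements as $g_1,g_2,\dots$ and put $\ell(g_i)=\ell_i=20(i+1)$ and $\xi_i=2^{-\ell_i/2}$. Take a finite quotient in which each $g_i\in E$ has order greater than $\ell_i$, and colour its elements independently at random. The event that a given progression with ratio $g_i$ is monochromatic has probability $\xi_i^2$. That progression meets at most $(\ell_i+1)(\ell_j+1)$ progressions with ratio $g_j$. Since $\sum_j(\ell_j+1)\xi_j<1/10$, we have
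$$\xi_i\prod_j(1-\xi_j)^{(\ell_i+1)(\ell_j+1)}\ge\xi_i\,e^{-(\ell_i+1)/5}\ge\xi_i^2 .$$
This is the hypothesis of the Local Lemma \cite[Lemma 5.1.1]{AS}. So with positive probability none of the events occurs.
\end{proof}

\subsection{The Proof of Theorem \ref{main}}

Only condition (c) for $\bar G$ remains. Let $\bar E\subset\bar G\ssm\{1\}$ be finite. Choose $\W$ to satisfy (c) for $E_0$ and for the sets $E(h,\rho_1)$ of Lemma \ref{l:avoid}, where $h$ runs over the elements represented by shallow periods of elements of $\bar E$. For each deep period write $Y=g_0Y_j$, and let $g_U\ne1$ be the image of $g_0^{-1}hg_0$. Choose $\chi$ as in Lemma \ref{l:colour} for these elements $g_U$. The translates of $\chi$ have the same property.

Suppose that a carrier of $\bar\W$ contains two points differing by $g^k$, where $g\in\bar E$. Join them by the geodesic labelled $U_0U^jU_1$. By ($*$), it lifts to a geodesic $[u,v]$ whose ends lie in the carriers at the ends of a chain. After a translation we may assume that the subpath $\eta$ labelled $U^j$ lies in $\gamma$. We shall bound $j$ in terms of $U$, independently of $\bar E$. This bounds $k$ in terms of $g$, as required.

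Suppose that $U$ is shallow. In the notation of Lemma \ref{l:chain}(3), $\eta$ cannot contain both $u_i$ and $v_i$. So if we remove a segment of length $2\max L_Y$ from each end of $\eta$, what remains contains no $u_i$ or $v_i$. If it is longer than $\max L_Y$, it therefore lies within $\rho_1$ of a single carrier of $\W$. Lemma \ref{l:avoid} bounds its length.

Suppose that $U$ is deep, and that $\eta$ contains $h^i\sigma$. By \eqref{e:ends} and Lemma \ref{l:chain}(2), the axis $h^iY$ occurs in the chain. By Lemma \ref{l:chain}(1), the two partners that it links are translates by $h^i$ of walls with positions $\approx\alpha$ and $\approx\beta$ on $Y$. If $e_i$ is the colour of $h^iY$, it follows that $e_iB$ differs by at most $\nu\,O(\theta)<B$ from the number of walls with positions in $[\alpha,\beta]$. Hence $e_i$ does not depend on $i$. But $e_i$ is the value at $\bar g_0g_U^{\,i}$ of a translate of $\chi$. So $\eta$ contains at most $\ell(g_U)$ consecutive segments $h^i\sigma$, and again $j$ is bounded. \hfill$\square$

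\section{Passing to the limit}

Fix a presentation $\langle t_1,t_2,\dots\mid\varrho_1,\varrho_2,\dots\rangle$ of a countable group $Q$. We shall obtain $N$ as a normal subgroup of a direct limit $\G$ of supple groups, with $\G/N\cong Q$.

\subsection{The Stages}

A \emph{stage} consists of the following data.
\begin{itemize}
\item A supple group $G$, generated by $a,b$ and finitely many of the $t_i$. The subgroup $N_G=\langle a,b\rangle$ is normal, and $G/N_G$ is presented by these $t_i$ and finitely many of the $\varrho_i$.
\item A homomorphism $f$ from $G$ onto a finite group $F$, with $f(N_G)=F$.
\item A finite set $P\subset G\ssm\{1\}$ of \emph{protected} elements, containing $[a,b]$.
\end{itemize}
We begin with the free group on $a,b$ and with $F$ trivial. At each stage $K=N_G\cap\ker f$ has finite index in $N_G$. It is finitely generated, and any two non-commuting elements of $N_G$ have non-commuting powers in $K$.

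We shall always apply Theorem \ref{main} with $x,y\in K$, with $k_j\in\ker f$, and with the current set $P$. The new relations then lie in $\ker f$, so $f$ descends to the quotient. Their effect on $G/N_G$ is to kill the $k_j$. Here are five ways of passing from one stage to the next.

\smallskip
\noindent(I) \emph{Adding a generator $t$.} Pass to $G*\langle t\rangle$, which is supple by Lemma \ref{l:free}, and put $f(t)=1$. Apply Theorem \ref{main} with the four elements $t^{\pm1}at^{\mp1}a^{-1}$ and $t^{\pm1}bt^{\mp1}b^{-1}$ as the $k_j$. This makes $\langle a,b\rangle$ normal again.

\smallskip
\noindent(II) \emph{Adding a relator $\varrho$.} Choose $z\in N_G$ with $f(z)=f(\varrho)$, and apply Theorem \ref{main} with $k_1=\varrho z^{-1}$.

\smallskip
\noindent(III) \emph{Enlarging a subgroup.} Given non-commuting $x_0,y_0\in N_G$, let $x,y\in K$ be non-trivial powers of them, and let $k_1,\dots,k_s$ generate $K$. In the quotient, $\langle x_0,y_0\rangle$ contains the image of $K$.

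\smallskip
\noindent(IV) \emph{Detecting an element $g\ne1$.} Add $g$ to $P$. For each generator $t$ of $G$ choose $z_t\in N_G$ with $f(z_t)=f(t)$, and apply Theorem \ref{main} with the $tz_t^{-1}$ as the $k_j$. The resulting group $G^+$ is generated by $a$ and $b$, and $g$ survives in it. By Lemma \ref{l:rf}, $G^+$ has a finite quotient $F'$ in which $g$ survives and through which $f$ factors. We now discard $G^+$, keep $G$, and replace $f$ by the composite $G\to G^+\to F'$. This maps $N_G$ onto $F'$.

\smallskip
\noindent(V) \emph{Obstructing an automorphism.} Let $a',b'\in N_G$. We shall arrange that one of the following holds: some element of $G$ conjugates $(a,b)$ to $(a',b')$; or there is a word $w$ such that one of $w(a,b)$ and $w(a',b')$ is trivial and the other is protected.

If there is a word for which exactly one of these two elements is trivial, we protect the other. If there is none, then $a\mapsto a'$, $b\mapsto b'$ defines an injective homomorphism $\phi:N_G\to N_G$. We use the following case of a theorem of Antol\'{\i}n, Minasyan and Sisto \cite[Theorem 7.1]{AMS}. If $H$ is a non-cyclic subgroup of a torsion-free hyperbolic group $G$, and a homomorphism $H\to G$ sends each non-trivial element to one commensurable with it in $G$, then that homomorphism is conjugation by an element of $G$.

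So we may assume that $\phi(x)$ is not commensurable with $x$ for some $x\neq1$. Passing to a power, we may take $x\in K$. Choose $y\in K$ not commuting with $x$. Apply Theorem \ref{main} with $s=1$, $k_1=1$ and $(x',y')=(\phi(x),\phi(y))$. In the quotient $w_1(x,y)$ is trivial and $w_1(x',y')$ is not, and we protect the latter. Commensurability was used in a similar way in \cite{Mi}.

\smallskip
There are only countably many words in $a,b,t_1,t_2,\dots$. We can therefore choose a sequence of stages $(G_i,f_i,P_i)$ in which each $t_j$ and each $\varrho_j$ is added, and each word and each pair of words is considered at some stage after its letters have appeared. When a word is considered we apply (IV) to it, if it is non-trivial. When a pair of words in $a,b$ is considered we apply (III), if they do not commute, and then (V).

Let $\G$ be the direct limit of the $G_i$, and let $N=\langle a,b\rangle\subset\G$. Then $\G$ is torsion-free, $N$ is normal, and $\G/N\cong Q$. Each $f_i$ induces a homomorphism $f_i:\G\to F_i$ with $f_i(N)=F_i$. Protected elements are non-trivial in $\G$, so $N$ is not abelian.

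\subsection{In Answer to Kargapolov's Question}

Let $g\in\G\ssm\{1\}$. A word representing $g$ is non-trivial at every stage where it is defined, so (IV) was applied to it. Hence $f_i(g)\ne1$ for some $i$, and $\G$ is residually finite. Moreover $g$ is protected from some stage $i$ onwards. Forming a free product does not change its centraliser. By Theorem \ref{main}(2), its centraliser in $\G$ is therefore the image of its centraliser in $G_i$, and so is cyclic.

It follows that abelian subgroups of $\G$ are cyclic. A non-abelian subgroup of $N$ contains a pair of elements to which (III) was applied. Therefore
\begin{equation}\label{e:open}
\text{every non-cyclic subgroup of $N$ contains $N\cap\ker f_i$ for some $i$.}
\end{equation}
Thus every subgroup of $N$ is cyclic or has finite index, and $N$ is Noetherian.

An infinite virtually polycyclic group has an infinite abelian normal subgroup. In $N$ such a subgroup would be cyclic, and its cyclic centraliser would have index at most $2$. A torsion-free virtually cyclic group is cyclic, and $N$ is not. This proves Theorem \ref{t:noeth}. \hfill$\square$

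\subsection{Automorphisms of Nikolov--Segal Type}

The centraliser of $N$ in $\G$ is trivial, because non-trivial elements have cyclic centralisers. So conjugation embeds $\G$ in $\Aut(N)$. Let $\phi$ be an automorphism of $N$, and consider the stage at which (V) was applied to words representing $\phi(a)$ and $\phi(b)$. The second alternative in (V) would persist in $N$, which is impossible for an automorphism. So the first holds, and $\phi$ is conjugation by an element of $\G$. Hence $\Aut(N)\cong\G$ and $\Out(N)\cong Q$, which proves Theorem \ref{t:out}. \hfill$\square$

\smallskip
Finite-index subgroups of $N$ are not cyclic, so \eqref{e:open} identifies the profinite completion $\hat N$ with $\varprojlim F_i$. The maps $f_i$ thus extend the inclusion $N\to\hat N$ to $\G$. Consequently every automorphism of $N$ becomes inner in $\hat N$. They also give a retraction of $\hat\G$ onto the normal subgroup $\hat N$, which is therefore a direct factor. If $Q$ is infinite then $N$, having trivial centraliser, is not a direct factor of any subgroup of finite index in $\G$. So the phenomenon studied in \cite{NS,Br} occurs for the full automorphism group of $N$. The following statement collects what has been proved.

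\begin{theorem}\label{t:precise}
For every countable group $Q$ there is a short exact sequence $1\to N\to\G\to Q\to1$ such that:
\begin{enumerate}
\item $\G$ is torsion-free and residually finite, and its non-trivial elements have cyclic centralisers;
\item $N$ is $2$-generated and non-abelian, and each of its subgroups is cyclic or has finite index;
\item conjugation induces isomorphisms $\G\cong\Aut(N)$ and $Q\cong\Out(N)$;
\item every automorphism of $N$ extends to an inner automorphism of $\hat N$, and $N\hookrightarrow\G$ induces an isomorphism from $\hat N$ to a direct factor of $\hat\G$.
\end{enumerate}
\end{theorem}

\end{document}
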